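\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\del{\partial}
\newcommand\eps{\varepsilon}
\newcommand\Dcal{\mathcal D}
\newcommand\Ecal{\mathcal E}
\newcommand\Gcal{\mathcal G}
\newcommand\Lcal{\mathcal L}
\newcommand\Mcal{\mathcal M}
\newcommand\Scal{\mathcal S}
\newcommand\Zcal{\mathcal Z}
\newcommand\bp{\mathbf p}
\newcommand\bq{\mathbf q}
\newcommand\bn{\mathbf n}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\title{Late-time geometry and geodesic completeness\\ of $T^2$--symmetric spacetimes with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

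\begin{document}
\maketitle

\begin{abstract}
We determine the behavior in the expanding direction of $T^2$--symmetric vacuum spacetimes on $T^3$ with non-vanishing twist. No smallness or polarization condition is imposed, and the metric need only be weakly regular. Apart from the pseudo-homogeneous solutions, every such spacetime approaches one of two explicit regimes at the rate $R^{-1/4}$, where $R$ is the area of the orbits. The regime depends only on whether a certain conserved quantity vanishes. We deduce that all smooth, expanding, $T^2$--symmetric vacuum spacetimes on $T^3$ are future causally geodesically complete. The proof rests on a new coercive monotone functional.

\medskip
\noindent{\bf R\'esum\'e. G\'eom\'etrie asymptotique et compl\'etude g\'eod\'esique des espaces-temps $T^2$--sym\'etriques.}
Nous d\'ecrivons l'expansion des espaces-temps vides \`a sym\'etrie $T^2$ sur $T^3$ dont le twist est non nul, sans hypoth\`ese de petitesse ni de polarisation, et en faible r\'egularit\'e. Hormis les solutions pseudo-homog\`enes, chacun tend vers l'un de deux r\'egimes explicites. Nous en d\'eduisons la compl\'etude future des g\'eod\'esiques causales de toutes les solutions r\'eguli\`eres en expansion.
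\end{abstract}

\section{Introduction}

This paper concerns solutions of the vacuum Einstein equations whose initial data are given on the torus $T^3$ and are invariant under an action of $T^2$. Our aim is to describe their {\sl geometry at late times} for data of {\sl arbitrary size}.

The global existence theory for this class is well established; cf.~Moncrief \cite{M}, Chru\'sciel \cite{C}, Berger, Chru\'sciel, Isenberg, and Moncrief \cite{BCIM}, and Isenberg and Weaver \cite{IW}. Unless it is flat, the maximal globally hyperbolic development of smooth data is foliated by the level sets of the area $R\in(R_*,\infty)$ of the orbits. LeFloch and Smulevici \cite{LS0,LS1} constructed this foliation for {\sl weakly regular} data, whose essential metric coefficients lie only in $H^1$. These theorems do not say how the metric behaves as $R\to\infty$, or whether a freely falling observer needs infinite time to get there. Completeness in the expanding direction is named as an open problem in \cite{LS0} and is conjectured by Smulevici \cite[Section 10.5]{S}. Le Floch and LeFloch \cite{LL} still list it as open in 2026.

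Several subclasses are understood. They are distinguished by the twist constant $K$ and by a conserved integral $B$, both defined in Section~\ref{sec:3}.
\begin{itemize}
\item For Gowdy spacetimes ($K=0$), asymptotics and completeness are due to Ringstr\"om \cite{R1}. Timelike completeness was extended to weak regularity in \cite{LS2}.
\item For $K\neq0$, Ringstr\"om \cite{R2} described the pseudo-homogeneous solutions. He also proved that the conformal length of the slices is unbounded for all other solutions, a large data result which does not provide sharp rates.
\item For $K\neq 0$, LeFloch and Smulevici \cite{LS3} obtained asymptotics and completeness for {\sl polarized} solutions which {\sl start close to the asymptotic regime}. See also \cite{R2} and, for the rescaling limits of these solutions, Lott \cite{Lott}. Berger, Isenberg, and Layne \cite{BIL1} extended these asymptotics to the codimension one class $B=0$, again under a smallness assumption.
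\item For the generic case $K\neq0$, $B\neq0$, the same authors \cite{BIL1,BIL2} found a different attractor numerically and outlined a possible strategy of proof. To our knowledge, these asymptotics had not been established even for small data.
\end{itemize}
Here we remove the smallness assumptions, treat the generic case, and prove the completeness conjecture for $T^2$--symmetric vacuum spacetimes with zero cosmological constant.

\section{Statement of the main result}

We orient time so that $R$ increases toward the future. In areal coordinates the metric is
\begin{equation}\label{metric}
g=e^{2(\eta-U)}\big(-dR^2+a^{-2}d\theta^2\big)+e^{2U}\big(dx+A\,dy+(G+AH)\,d\theta\big)^2+e^{-2U}R^2\big(dy+H\,d\theta\big)^2,
\end{equation}
with coefficients depending on $(R,\theta)\in[R_0,\infty)\times S^1$, where $R_0>0$. The energy density of the gravitational waves is
\[
E:=a^{-1}U_R^2+aU_\theta^2+\frac{e^{4U}}{4R^2}\big(a^{-1}A_R^2+aA_\theta^2\big).
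\]
Following \cite{R2}, a solution is called {\sl pseudo-homogeneous} if $U$ and $A$, and hence $\eta$, do not depend on $\theta$. The remaining terminology is fixed in the next section.

\begin{theorem}\label{main}
Let $(\Mcal,g)$ be any weakly regular $T^2$--symmetric vacuum spacetime on $T^3$, with areal time $R\in[R_0,\infty)$.
\begin{itemize}
\item {\bf Late-time asymptotics.} Suppose that $K\neq0$ and that $g$ is not pseudo-homogeneous, and set $\sigma:=\sgn B\in\{-1,0,1\}$. Then there are a constant $U_\infty$ and a positive continuous function $\rho_\infty$ on $S^1$ such that, as $R\to\infty$ and uniformly in $\theta$,
\begin{equation}\label{asym}
\begin{aligned}
U&=\frac{\sigma^2}{4}\ln R+U_\infty+O(R^{-1/4}),
&\qquad R^{-1}e^{2U}A&=\sigma+O(R^{-1/4}),\\
K^2R^{-2}e^{2\eta}&=1+O(R^{-1/4}),
& R^{-1/2}a^{-1}&=\rho_\infty(\theta)+O(R^{-1/4}).
\end{aligned}
\end{equation}
Moreover,
\begin{equation}\label{asymE}
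R^{3/2}\int_{S^1}E\,d\theta=\frac54\int_{S^1}\rho_\infty\,d\theta+O(R^{-1/4}).
\end{equation}

\item {\bf Geodesic completeness.} If $g$ is smooth, then, with no other assumption, every future inextendible causal geodesic is future complete. Along it, $\ln R$ grows at most linearly in the affine parameter. If $g$ is only weakly regular, the same holds for limits of causal geodesics of smooth approximating solutions, in the sense of Proposition~\ref{weakgeo}.
\end{itemize}
In particular, the maximal globally hyperbolic development of any smooth $T^2$--symmetric vacuum data on $T^3$ is either flat or causally geodesically complete in its expanding direction.
\end{theorem}

For $B=0$, the regime \eqref{asym} is the one found for small data in \cite{LS3,BIL1}. For $B\neq0$, however small, the length $e^U$ of the Killing field $\del_x$ grows like $R^{1/4}$ instead of converging. This confirms the instability observed in \cite{BIL1,BIL2}.

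The proof has four steps. The main new ingredient is the entropy of Section~\ref{sec:4}, which drives every solution with $K\neq0$ into a regime of small spatial oscillation. In Section~\ref{sec:5} we show that four spatial averages then obey an autonomous differential system, up to exponentially small errors. In Section~\ref{sec:6} we find a global Lyapunov function for this system. In Section~\ref{sec:7} we prove a concavity inequality for $\ln R$ along causal geodesics.

Two techniques are borrowed. Lower order corrections to the energy go back to Choquet-Bruhat and Moncrief \cite{CBM} and Ringstr\"om \cite{R1}. Weighted averages and the reduction to a finite dimensional system come from \cite{LS3} (see also \cite{R2,BIL1}), where the system is planar and is studied near its equilibrium.

\section{Weakly regular $T^2$--symmetric spacetimes}\label{sec:3}

A constant linear change of $(x,y)$ makes the twist constant of $\del_x$ vanish. We denote the other twist constant by $K$.

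\begin{definition}\label{def}
By a {\bf weakly regular $T^2$--symmetric vacuum spacetime} we mean a metric \eqref{metric} on $\Mcal=[R_0,\infty)\times T^3$ with the following properties.
\begin{enumerate}
\item {\bf Regularity.} As functions of $R$ with values in function spaces on $S^1$,
\[
U,A\in C^0(H^1)\cap C^1(L^2),\qquad \eta\in C^0(W^{1,1})\cap C^1(L^1).
\]
The function $a$ is positive and continuous, and $G,H$ are locally bounded.

\item {\bf Evolution equations.} In the sense of distributions,
\begin{align*}
(Ra^{-1}U_R)_R-(RaU_\theta)_\theta&=\frac{e^{4U}}{2R}\big(a^{-1}A_R^2-aA_\theta^2\big),\\
(R^{-1}a^{-1}e^{4U}A_R)_R-(R^{-1}ae^{4U}A_\theta)_\theta&=0,\\
(a^{-1}\eta_R)_R-(a\eta_\theta)_\theta&=-a^{-1}U_R^2+aU_\theta^2+\frac{e^{4U}}{4R^2}\big(a^{-1}A_R^2-aA_\theta^2\big)\\
&\quad-R^{-3/2}\big(R^{3/2}(a^{-1})_R\big)_R,\\
(2\ln a)_R&=-K^2R^{-3}e^{2\eta}.
\end{align*}

\item {\bf Constraint and twist equations.}
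\begin{gather*}
\eta_R+\frac{K^2e^{2\eta}}{4R^3}=aRE,\qquad \eta_\theta=2RU_RU_\theta+\frac{e^{4U}}{2R}A_RA_\theta,\\
H_R=KR^{-3}a^{-1}e^{2\eta},\qquad G_R=-AH_R.
\end{gather*}
\end{enumerate}
\end{definition}

We use two existence results. First, weakly regular expanding data with constant area $R_0$ have a future development of this form, obtained as a limit of smooth solutions \cite{LS0,LS1}. Second, a non-flat maximal development of smooth data is covered by coordinates \eqref{metric} with $R\in(R_*,\infty)$, so it satisfies Definition~\ref{def} for every $R_0>R_*$ \cite{C,BCIM}. Everything else is proved below.

The equation for $A$ shows that
\[
B:=\int_{S^1}R^{-1}a^{-1}e^{4U}A_R\,d\theta
\]
is constant. From now on the time variable is $\tau:=\ln R\geq\tau_0:=\ln R_0$, a prime denotes $d/d\tau$, and $\int$ stands for $\int_{S^1}d\theta$. We introduce
\begin{gather*}
m:=\frac1{aR},\qquad w:=\frac{K^2e^{2\eta}}{R^2},\qquad P:=2U-\tau,\\
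p:=2U_\tau,\quad q:=\frac{2U_\theta}m,\quad r:=e^PA_\tau,\quad s:=\frac{e^PA_\theta}m,\qquad \eps:=p^2+q^2+r^2+s^2=4R^2aE.
\end{gather*}

Weak regularity enters only through the following product rule, which is proved by mollifying $\psi$. If $f_1,f_2\in C^0(L^2)$, $k\in C^0(L^1)$, and $\psi\in C^0(H^1)\cap C^1(L^2)$, then
\begin{equation}\label{product}
(f_1)_\tau-(f_2)_\theta=k\quad\Longrightarrow\quad(\psi f_1)_\tau-(\psi f_2)_\theta=\psi k+\psi_\tau f_1-\psi_\theta f_2 .
\end{equation}
The equations for $U$ and $A$, together with the equality of mixed derivatives, become
\begin{equation}\label{wave}
\begin{aligned}
(mp)_\tau-q_\theta&=m(r^2-s^2-p),&\qquad (mq)_\tau-p_\theta&=0,\\
(mr)_\tau-s_\theta&=m(qs-pr),& (ms)_\tau-r_\theta&=m(ps-qr-s).
\end{aligned}
\end{equation}
The equation for $a$ and the constraints become
\begin{equation}\label{meta}
m_\tau=\Big(\frac w2-1\Big)m,\qquad \eta_\tau=\frac{\eps-w}4,\qquad \eta_\theta=\frac m2(pq+rs).
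\end{equation}
When $K\neq0$ we therefore have
\begin{equation}\label{weq}
(\ln w)_\tau=\tfrac12(\eps-w-4),\qquad(\ln w)_\theta=m(pq+rs).
\end{equation}
By \eqref{meta}, the wave equation for $\eta$, multiplied by $4R$, reads
\[
\big(m(\eps-w)\big)_\tau-2(pq+rs)_\theta=m(q^2+r^2-p^2-s^2)-2(mw)_\tau-3mw .
\]
Adding $4m_\tau=m(2w-4)$ gives the energy identity
\begin{equation}\label{local}
\big(m(\eps+w+4)\big)_\tau-2(pq+rs)_\theta=m\big(q^2+r^2-p^2-s^2-w-4\big).
\end{equation}

We assume $K\neq0$ in Sections \ref{sec:4} to \ref{sec:6}. We write
\[
\Lcal:=\int m,\qquad \bar f=\la f\ra:=\frac1\Lcal\int mf,\qquad \tilde f:=f-\bar f,
\]
so that $\bar q=0$. By \eqref{meta},
\begin{equation}\label{mean1}
(\ln\Lcal)'=\frac{\bar w}2-1,\qquad \la f\ra'=\la f_\tau\ra+\frac12\la w\tilde f\ra\quad\text{for } f\in C^1(L^1).
\end{equation}
Similarly, a balance law $(mf)_\tau-k_\theta=m\alpha$ with $f,k,\alpha\in C^0(L^1)$ implies
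\begin{equation}\label{mean2}
\bar f{}'=\bar\alpha+\Big(1-\frac{\bar w}2\Big)\bar f .
\end{equation}
The letters $C,c$ denote positive constants which may depend on the solution but not on $\tau$.

\section{A monotone entropy}\label{sec:4}

Define the energy, the entropy, and the dissipation by
\begin{gather*}
\Ecal:=\int m(\eps+w+4),\qquad \Scal:=\Ecal-2\int m\ln\frac w2,\\
\Dcal:=\int m\Big(2p^2+2s^2+(w-2)\ln\frac w2\Big).
\end{gather*}
Each term in $\Dcal$ is non-negative. Energies similar to $\Ecal$ appear in \cite{R2}. The logarithmic term is what produces monotonicity at this scaling.

\begin{lemma}[Entropy identity]\label{entropy}
One has $\Scal'=-\Dcal$ and $\frac12\Ecal\leq\Scal\leq2(\Ecal+\Dcal)$.
\end{lemma}

\begin{proof}
By \eqref{local},
\begin{equation}\label{Eprime}
\Ecal'=\int m\big(q^2+r^2-p^2-s^2-w-4\big)=2\int m(q^2+r^2)-\Ecal .
\end{equation}
By \eqref{meta} and \eqref{weq},
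\[
\Big(2\int m\ln\frac w2\Big)'=\int m(w-2)\ln\frac w2+\int m(\eps-w-4).
\]
Subtracting gives $\Scal'=-\Dcal$. The lower bound on $\Scal$ follows from $2\ln(w/2)\leq w/2$. For the upper bound, $-2\ln(w/2)$ is at most $2$ when $w\geq1$, and at most $2(w-2)\ln(w/2)$ when $w\leq1$. Hence $\Scal\leq\Ecal+2\Lcal+2\Dcal$, and $4\Lcal\leq\Ecal$.
\end{proof}

In particular $\Ecal\leq C_0:=2\Scal(\tau_0)$. Since $P_\theta=mq$, and by \eqref{weq}, the spatial oscillations are bounded:
\begin{equation}\label{osc0}
\|\tilde P\|_\infty\leq\int m|q|\leq(\Lcal\Ecal)^{1/2}\leq C_0,\qquad \osc_{S^1}\ln w\leq\Ecal\leq C_0 .
\end{equation}

The dissipation does not control $q$ and $r$. Indeed, it vanishes for the local solution $A=0$, $2U=\sqrt6\,\theta$, $m=1$, $w=2$, which is not periodic in $\theta$. We recover $q$ and $r$ from two identities which use periodicity. The idea of using the equation for $U$ to control $r$ appears in \cite{LS2,BIL1}.

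\begin{proposition}[Decay for large data]\label{decay}
There are $C,c>0$, depending only on $\Scal(\tau_0)$, such that $\Ecal(\tau)\leq2\Scal(\tau)\leq Ce^{-c(\tau-\tau_0)}$.
\end{proposition}

\begin{proof}
Let $I:=\int mp$ and $\Gamma_0:=\int m\tilde Pp$. By \eqref{mean1}, $\tilde P_\tau=\tilde p-\frac12\la w\tilde P\ra$. Thus \eqref{wave} and \eqref{product} give
\begin{align*}
I'&=-I+\int m(r^2-s^2),\\
\Gamma_0'&=-\Gamma_0-\int mq^2+\int m\tilde p^{\,2}-\frac12\la w\tilde P\ra I+\int m\tilde P(r^2-s^2).
\end{align*}
By the Cauchy--Schwarz inequality and \eqref{osc0},
\begin{gather*}
|I|+|\Gamma_0|\leq C\min\big(\Ecal,(\Ecal\Dcal)^{1/2}\big),\\
|\la w\tilde P\ra I|\leq\frac\Ecal\Lcal\,(\Lcal\Ecal)^{1/2}(\Lcal\Dcal)^{1/2}\leq C_0(\Ecal\Dcal)^{1/2}.
\end{gather*}
Since $\int m(\tilde p^{\,2}+s^2)\leq\Dcal$, it follows that
\begin{align*}
\int mr^2&\leq I'+C\big(\Dcal+(\Ecal\Dcal)^{1/2}\big),\\
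\int mq^2&\leq-\Gamma_0'+C_0\int mr^2+C\big(\Dcal+(\Ecal\Dcal)^{1/2}\big).
\end{align*}
Set $\Gcal:=\Ecal+2\Gamma_0-2(1+C_0)I$. Then $|\Gcal|\leq C\Scal$ and, by \eqref{Eprime},
\[
\Gcal'\leq-\Ecal+C\big(\Dcal+(\Ecal\Dcal)^{1/2}\big)\leq-\tfrac12\Ecal+C\Dcal .
\]
For a sufficiently small $\delta>0$ we have $\delta|\Gcal|\leq\Scal/2$ and, by Lemma~\ref{entropy},
\[
(\Scal+\delta\Gcal)'\leq-\frac\delta2(\Ecal+\Dcal)\leq-\frac\delta4\Scal\leq-\frac\delta6(\Scal+\delta\Gcal).\qedhere
\]
\end{proof}

\section{Effective equations for the averages}\label{sec:5}

\subsection{The normalized energy}

Set
\[
h:=\frac\Ecal\Lcal=\bar\eps+\bar w+4\geq4,\qquad W:=\exp\la\ln w\ra,\qquad\kappa:=\la\tilde w\ln(w/\bar w)\ra\geq0 .
\]
From \eqref{Eprime}, \eqref{mean1}, and \eqref{weq},
\begin{equation}\label{hW}
h'=2\la q^2+r^2\ra-\frac{\bar w}2h,\qquad(\ln W)'=\frac12(\bar\eps-\bar w-4+\kappa)=\frac h2-\bar w-4+\frac\kappa2 .
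\end{equation}

\begin{lemma}\label{linear}
One has $h\leq C(1+\tau-\tau_0)$.
\end{lemma}

\begin{proof}
Jensen's inequality gives $W\leq\bar w$. Since $\osc\ln w\leq\Ecal\to0$, for large $\tau$ we also have $\bar w\leq2W$ and $\kappa\leq\bar w$. For such $\tau$,
\begin{align*}
(h+W-4\ln W)'&=2\big(\la q^2+r^2\ra-h\big)+\frac h2(W-\bar w)+(4-W)\Big(\bar w+4-\frac\kappa2\Big).
\end{align*}
The first two terms are non-positive. The last one is non-positive if $W\geq4$, and is at most $48$ otherwise. Since $W-4\ln W$ is bounded below, the lemma follows.
\end{proof}

We write $O_*(f)$ for any quantity bounded in absolute value by $C\Lcal h^kf$, where $k$ is an absolute constant. By Proposition~\ref{decay} and Lemma~\ref{linear}, {\sl every $O_*(1)$ term decays exponentially in $\tau$.}

\subsection{The energy of the inhomogeneous part}

Define
\[
\Zcal:=\la\tilde p^{\,2}+q^2+\tilde r^2+s^2\ra=\bar\eps-\bar p^{\,2}-\bar r^2\leq h .
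\]
We have no lower bound on $\Zcal$ yet, so the errors in its equation must be estimated relative to $\Zcal$ itself. We shall use
\begin{equation}\label{osc1}
\|\tilde P\|_\infty\leq\Lcal\Zcal^{1/2},\qquad\|\tilde w\|_\infty+\|w-W\|_\infty\leq C\bar w\Lcal(h\Zcal)^{1/2},\qquad|\bar s|\leq C\Lcal\Zcal .
\end{equation}
The first bound follows from $P_\theta=mq$. The second follows from $\osc\ln w\leq\Lcal\la|pq+rs|\ra\leq\Lcal(h\Zcal)^{1/2}$ and \eqref{osc0}. For the third, $\int A_\theta=0$ gives $\bar s=\la(1-e^{-\tilde P})s\ra$.

If $\alpha$ is a fixed polynomial of degree at most two in $(p,q,r,s)$, the Cauchy--Schwarz inequality also gives
\begin{equation}\label{poly}
\la|\tilde\alpha|\ra\leq2\la|\alpha-\alpha(\bar p,0,\bar r,0)|\ra\leq C(h\Zcal)^{1/2}.
\end{equation}
Finally, consider the three averaged null forms
\[
Q_1:=\la\tilde p^{\,2}-q^2\ra,\qquad Q_2:=\la\tilde r^2-s^2\ra,\qquad Q_3:=\la\tilde p\tilde r-qs\ra,
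\]
which satisfy $|Q_i|\leq\Zcal$.

\begin{lemma}\label{exact}
One has
\begin{align}
\bar p{}'&=\bar r^2-\frac{\bar w}2\bar p+Q_2,\qquad\bar r'=\bar r\Big(1-\bar p-\frac{\bar w}2\Big)-Q_3,\label{pr}\\
\Zcal'&=(1-\bar w)\Zcal-Q_1+(1-2\bar p)Q_2+2\bar rQ_3+O_*(\Zcal).\label{Z}
\end{align}
Either the solution is pseudo-homogeneous, or $\Zcal>0$ for all $\tau\geq\tau_0$.
\end{lemma}

\begin{proof}
The identities \eqref{pr} follow from \eqref{wave}, \eqref{mean2}, and $\bar q=0$. Next, $(mw)_\tau=\frac12mw(\eps-6)$, so $\bar w'=\frac12\la w\eps\ra-2\bar w-\frac12\bar w^2$. Subtracting this from the equation for $h$ in \eqref{hW} yields
\[
\bar\eps{}'=2\la q^2+r^2\ra-\bar w\bar\eps-\tfrac12\la\tilde w\tilde\eps\ra .
\]
Together with \eqref{pr}, this gives
\[
\Zcal'=2\la q^2+\tilde r^2\ra-\bar w\Zcal-2\bar pQ_2+2\bar rQ_3-\tfrac12\la\tilde w\tilde\eps\ra .
\]
Now $2\la q^2+\tilde r^2\ra=\Zcal-Q_1+Q_2$, and $\la\tilde w\tilde\eps\ra=O_*(\Zcal)$ by \eqref{osc1} and \eqref{poly}. This proves \eqref{Z}.

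On a compact time interval, \eqref{Z} bounds $|\Zcal'|$ by a multiple of $\Zcal$. So $\Zcal$ vanishes either nowhere or identically, and in the latter case $U_\theta=A_\theta=0$.
\end{proof}

The next lemma is a div--curl argument. It shows that the null forms are time derivatives, up to admissible errors.

\begin{lemma}\label{null}
There are $C^1$ functions $\Gamma_1,\Gamma_2,\Gamma_3$ of $\tau$ such that $\Gamma_i=O_*(\Zcal)$ and $\Gamma_i'=Q_i+O_*(\Zcal)$.
\end{lemma}

\begin{proof}
Let $(f,k)$ be either $(p,q)$ or $(r,s)$. By \eqref{wave}, $(mf)_\tau-k_\theta=m\alpha$ and $(mk)_\tau-f_\theta=m\beta$, where $\alpha,\beta$ are polynomials of degree at most two. By \eqref{meta} and \eqref{mean2},
\[
(m\tilde f)_\tau-\tilde k_\theta=m\alpha^\sharp,\qquad(m\tilde k)_\tau-\tilde f_\theta=m\beta^\sharp,
\]
where $\alpha^\sharp:=\tilde\alpha-\frac12\bar f\tilde w$ and $\beta^\sharp:=\tilde\beta-\frac12\bar k\tilde w$ have zero average. Since $\bar w\Lcal\leq C_0$, the estimates \eqref{osc1} and \eqref{poly} give $\la|\alpha^\sharp|\ra+\la|\beta^\sharp|\ra\leq Ch\Zcal^{1/2}$.

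For a function on $S^1$ with zero integral, let $\del_\theta^{-1}$ denote its primitive with zero integral. This operator maps $L^1$ to $L^\infty$ with norm at most one. Given two pairs $(f_1,k_1)$ and $(f_2,k_2)$ as above, set
\[
\psi:=\del_\theta^{-1}(m\tilde k_1),\qquad\chi:=\del_\theta^{-1}(m\beta_1^\sharp),\qquad\Gamma:=\la\psi\tilde f_2\ra .
\]
Then $\|\psi\|_\infty\leq\Lcal\Zcal^{1/2}$, $\|\chi\|_\infty\leq C\Lcal h\Zcal^{1/2}$, and $|\Gamma|\leq\Lcal\Zcal$. Moreover, $\psi_\tau$ differs from $\tilde f_1+\chi$ by a continuous function of $\tau$ alone. Thus \eqref{product} applies to $\psi$. Using \eqref{mean2} and $\la\tilde f_2\ra=0$, we obtain
\[
\Gamma'=\la\tilde f_1\tilde f_2-\tilde k_1\tilde k_2\ra+\la\chi\tilde f_2\ra+\la\psi\alpha_2^\sharp\ra+\Big(1-\frac{\bar w}2\Big)\Gamma
=\la\tilde f_1\tilde f_2-\tilde k_1\tilde k_2\ra+O_*(\Zcal).
\]
For the three choices of pairs, the main term is $Q_1$, $Q_2+\bar s^2$, or $Q_3$. Finally $\bar s^2=O_*(\Zcal)$ by \eqref{osc1}.
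\end{proof}

\subsection{The closed system}

We now define the corrected unknowns
\[
X:=\bar p-\Gamma_2,\qquad Y:=\la e^{\tilde P}r\ra,\qquad Z:=\Zcal+\Gamma_1-(1-2\bar p)\Gamma_2-2\bar r\Gamma_3 .
\]
By \eqref{osc1} and Lemma~\ref{null},
\begin{equation}\label{compare}
X=\bar p+O_*(1),\quad Y=\bar r+O_*(1),\quad Z=\Zcal\big(1+O_*(1)\big),\quad W=\bar w+O_*(1).
\end{equation}

\begin{proposition}\label{system}
Suppose that the solution is not pseudo-homogeneous. Then $\sgn Y=\sigma$. For all large $\tau$ one has $Z>0$ and
\begin{equation}\label{ODE}
\begin{aligned}
X'&=Y^2-\tfrac12WX+O_*(1),\\
(\ln|Y|)'&=1-X-\tfrac12W+O_*(1)\qquad\text{if }B\neq0,\\
(\ln Z)'&=1-W+O_*(1),\\
(\ln W)'&=\tfrac12\big(X^2+Y^2+Z-W-4\big)+O_*(1).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
We use \eqref{compare} throughout. The first equation follows from \eqref{pr} and Lemma~\ref{null}. The fourth follows from \eqref{hW}, since $\kappa=O_*(1)$.

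The conservation law for $B$ reads $B=\int me^{P+\tau}r=\Lcal e^{\bar P+\tau}Y$, which gives the sign of $Y$. By \eqref{mean1},
\begin{equation}\label{Pbar}
\bar P'=\bar p-1+O_*(1).
\end{equation}
If $B\neq0$, the second equation now follows from $(\ln|Y|)'=-\bar P'-1-(\ln\Lcal)'$.

Finally, \eqref{pr} gives $|\bar p{}'|+|\bar r'|\leq Ch^{3/2}$. Hence \eqref{Z} and Lemma~\ref{null} give $Z'=(1-\bar w)\Zcal+O_*(\Zcal)$. Since $\Zcal>0$, we have $Z>0$ for large $\tau$, and dividing by $Z$ yields the third equation.
\end{proof}

\section{Late-time asymptotics}\label{sec:6}

\begin{proposition}\label{converge}
Suppose that the solution is not pseudo-homogeneous. Then $h$ is bounded, $\Lcal\leq Ce^{-\tau/2}$, and
\[
(X,Y,Z,W)=(X_*,Y_*,Z_*,1)+O(e^{-\tau/4}),\qquad(X_*,Y_*,Z_*):=\Big(\frac{\sigma^2}2,\frac\sigma2,5-\frac{\sigma^2}2\Big).
\]
\end{proposition}

\begin{proof}
{\sl Step 1. A Lyapunov function.} The logarithmic terms below are modeled on the classical first integral of the Lotka--Volterra system.

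If $B=0$, then $Y\equiv0$. We set $u:=(X,\ln Z,\ln W)$ and
\[
V:=X^2+Z-5\ln Z+2(W-\ln W).
\]
By \eqref{ODE},
\begin{align*}
V'&=-WX^2+(Z-5)(1-W)+(W-1)(X^2+Z-W-4)+O_*(1)\\
&=-X^2-(W-1)^2+O_*(1).
\end{align*}
If $B\neq0$, we set $u:=(X,\ln Y^2,\ln Z,\ln W)$ and
\[
V:=X^2-X+Y^2-\tfrac12\ln|Y|+Z-\tfrac92\ln Z+2(W-\ln W).
\]
Then
\begin{align*}
V'&=(2X-1)\big(Y^2-\tfrac12WX\big)+\big(2Y^2-\tfrac12\big)\big(1-X-\tfrac12W\big)\\
&\quad+\big(Z-\tfrac92\big)(1-W)+(W-1)(X^2+Y^2+Z-W-4)+O_*(1)\\
&=-\big(X-\tfrac12\big)^2+\tfrac12\big(X-\tfrac12\big)(W-1)-(W-1)^2+O_*(1).
\end{align*}
In both computations, the errors in \eqref{ODE} are multiplied by factors of size $O(h)$, so they remain $O_*(1)$. In both cases, therefore,
\[
V'\leq-\tfrac34\big((X-X_*)^2+(W-1)^2\big)+Ce^{-c\tau}.
\]

{\sl Step 2. Convergence.} The function $V$ is bounded below and tends to infinity as $|u|\to\infty$. Hence $u$ is bounded for large $\tau$. So $h$ is bounded by \eqref{compare}, and $u$ is Lipschitz by \eqref{ODE}. The function $(X-X_*)^2+(W-1)^2$ is then integrable and Lipschitz, so $X\to X_*$ and $W\to1$.

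If a function converges and its derivative is the sum of a Lipschitz function and an $o(1)$ term, then that Lipschitz function tends to zero. Applying this to $X$ and to $\ln W$ gives $Y^2\to X_*/2$ and $X^2+Y^2+Z\to5$. Thus $u$ converges to the equilibrium $u_*$ corresponding to $(X_*,Y_*,Z_*,1)$.

{\sl Step 3. The rate.} For $B=0$ and $B\neq0$ respectively, the linearization of \eqref{ODE} at $u_*$ has the matrix
\[
\begin{pmatrix}-\frac12&0&0\\[2pt]0&0&-1\\[2pt]0&\frac52&-\frac12\end{pmatrix},
\qquad
\begin{pmatrix}-\frac12&\frac14&0&-\frac14\\[2pt]-2&0&0&-1\\[2pt]0&0&0&-1\\[2pt]\frac12&\frac18&\frac94&-\frac12\end{pmatrix}.
\]
The first has eigenvalues $-\frac12$ and $\frac14(-1\pm i\sqrt{39})$. The second has characteristic polynomial $(z^2+\frac z2)^2+3(z^2+\frac z2)+\frac98$, with the four distinct roots
\[
\tfrac14\Big(-1\pm i\sqrt{23+12\sqrt2}\Big),\qquad\tfrac14\Big(-1\pm i\sqrt{23-12\sqrt2}\Big).
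\]
Let $\phi$ be the norm of $u-u_*$ for a Hermitian product in which an eigenbasis is orthonormal. Since $h$ is bounded, for almost all large $\tau$ we have
\[
\phi'\leq-\tfrac14\phi+C\phi^2+C\Lcal .
\]
As $\phi\to0$ and $\Lcal$ decays exponentially, $\phi$ decays exponentially too. Then $(\ln\Lcal)'=-\frac12+O(\phi+\Lcal)$ gives $\Lcal\leq Ce^{-\tau/2}$. Finally,
\[
(e^{\tau/4}\phi)'\leq C\phi\,(e^{\tau/4}\phi)+Ce^{-\tau/4},
\]
and $e^{\tau/4}\phi$ is bounded by Gronwall's lemma.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{main}]
By \eqref{osc1} and Proposition~\ref{converge}, $w=1+O(e^{-\tau/4})$ uniformly in $\theta$. This is the statement on $\eta$. The statement on $a$ follows by integrating
\[
\big(\ln(R^{-1/2}a^{-1})\big)_\tau=\tfrac12(w-1).
\]
Next, \eqref{Pbar} gives $\bar P'=X_*-1+O(e^{-\tau/4})$, and $\|\tilde P\|_\infty\leq Ce^{-\tau/2}$. Since $2U=P+\tau$, this proves the statement on $U$. The formula \eqref{asymE} follows from $4R^2\int E=\bar\eps\int a^{-1}$ and $\bar\eps=5+O(e^{-\tau/4})$.

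It remains to treat $A$. We have $e^{\bar P}\|\tilde A\|_\infty\leq\int e^{-\tilde P}m|s|\leq Ce^{-\tau/2}$. By \eqref{mean1}, the function $\zeta:=e^{\bar P}\bar A$ satisfies
\[
\zeta'=\bar P'\zeta+\la e^{-\tilde P}r\ra+\tfrac12e^{\bar P}\la w\tilde A\ra=\big(X_*-1+O(e^{-\tau/4})\big)\zeta+Y_*+O(e^{-\tau/4}).
\]
Since $1-X_*\geq\frac12$, the function $\zeta$ is bounded, and then
\[
\zeta=\frac{Y_*}{1-X_*}+O(e^{-\tau/4})=\sigma+O(e^{-\tau/4}).
\]
We conclude by writing $R^{-1}e^{2U}A=e^{\tilde P}(\zeta+e^{\bar P}\tilde A)$.
\end{proof}

For completeness of geodesics, only the following rough bound is needed. It also holds in the pseudo-homogeneous case, where sharper asymptotics are given in \cite{R2}.

\begin{lemma}\label{orbits}
Every solution with $K\neq0$ satisfies $e^P(1+|A|)\leq CR^{3/2}$.
\end{lemma}

\begin{proof}
If the solution is not pseudo-homogeneous, the left-hand side is bounded by \eqref{asym}. Otherwise $q=s=0$, and $p,r,w$ depend only on $\tau$. With $\ell:=R\Lcal$, the equations \eqref{mean1}, \eqref{pr}, \eqref{hW}, and \eqref{weq} give
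\[
\ell'=\tfrac12w\ell,\qquad(\ell p)'=\ell r^2,\qquad(\ell h)'=2\ell r^2,\qquad\big(\ln(\ell w)\big)'=\tfrac12(p^2+r^2-4).
\]
Thus $\ell(h-2p)=\ell\big((p-1)^2+r^2+w+3\big)$ is constant. As $\ell$ is increasing, $\ell,p,r,w$ are all bounded. Both $\ell$ and $\ell p$ are monotone, so $p$ has a limit. This limit is at most $2$, because $\ell w$ is bounded. Hence $P'=p-1\leq3/2$ for large $\tau$. The lemma follows from $(e^P)'=P'e^P$ and $(e^PA)'=P'e^PA+r$.
\end{proof}

\section{Future geodesic completeness}\label{sec:7}

In this section $K$ is arbitrary. Suppose first that $g$ is smooth. Let $\xi=\xi(\lambda)$ be an affinely parametrized, future directed causal geodesic, and let a dot denote $d/d\lambda$. Then $\dot\tau>0$, and the quantities
\[
\mu^2:=-g(\dot\xi,\dot\xi)\geq0,\qquad J_x:=g(\dot\xi,\del_x),\qquad J_y:=g(\dot\xi,\del_y)
\]
are constant. As in \cite{LS2}, we avoid pointwise bounds on the Christoffel symbols by looking for an almost monotone component of $\dot\xi$. For the component $\dot\tau$, the error turns out to contain no derivative of the metric at all.

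\begin{lemma}[Concavity of $\ln R$]\label{concave}
Along $\xi$ one has $\ddot\tau\leq\frac14\Phi^2+\Phi\,\dot\tau$, where
\begin{equation}\label{Phi}
\Phi:=\frac{|K|}{R^2}\Big(\mu^2Re^P+J_x^2+e^{2P}(J_y-AJ_x)^2\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $N:=Re^{\eta-U}$ and use the orthonormal coframe
\begin{gather*}
\omega^0=N\,d\tau,\qquad\omega^1=Nm\,d\theta,\\
\omega^2=e^U\big(dx+A\,dy+(G+AH)\,d\theta\big),\qquad\omega^3=Re^{-U}(dy+H\,d\theta).
\end{gather*}
Set $\varpi:=Ke^\eta/R$, so that $\varpi^2=w$. By the twist equations,
\[
\del_\tau\omega^1=(\ln Nm)_\tau\,\omega^1,\qquad\del_\tau\omega^2=\frac p2\,\omega^2+r\,\omega^3,\qquad\del_\tau\omega^3=\Big(1-\frac p2\Big)\omega^3+\varpi\,\omega^1 .
\]
With the plane vectors $\bp:=(p-1,r)$ and $\bq:=(q,s)$, the equations \eqref{meta} give
\begin{gather*}
(\ln N)_\tau=\frac{|\bp|^2+|\bq|^2-w+3}4,\qquad(\ln N)_\theta=\frac m2\,\bp\cdot\bq,\\
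(\ln Nm)_\tau=\frac{|\bp|^2+|\bq|^2+w-1}4 .
\end{gather*}

Let $v_i:=\omega^i(\dot\xi)/\omega^0(\dot\xi)$. The Euler--Lagrange equation for $\tau$ is
\[
\frac d{d\lambda}(N^2\dot\tau)=NN_\tau\dot\tau^2-\sum_{i=1}^3\omega^i(\dot\xi)\,(\del_\tau\omega^i)(\dot\xi).
\]
Since $\dot\theta=v_1\dot\tau/m$, it can be written as
\[
-\frac{\ddot\tau}{\dot\tau^2}=(\ln N)_\tau+\frac{2v_1}m(\ln N)_\theta+v_1^2(\ln Nm)_\tau+\frac p2v_2^2+rv_2v_3+\Big(1-\frac p2\Big)v_3^2+\varpi v_1v_3 .
\]
Put $b:=1-v_1^2$ and $\bn:=(v_2^2-v_3^2,\,2v_2v_3)$. Causality means that $|\bn|=v_2^2+v_3^2\leq b$. Substituting the derivatives of $N$ gives
\begin{equation}\label{hess}
-\frac{\ddot\tau}{\dot\tau^2}=\frac{3-v_1^2}4+\frac{|\bp+v_1\bq|^2+|\bq+v_1\bp|^2}4+\frac{|\bn|+\bp\cdot\bn}2-\frac{bw}4+\varpi v_1v_3 .
\end{equation}
Because $b\,\bp=(\bp+v_1\bq)-v_1(\bq+v_1\bp)$, the second term is at least $b^2|\bp|^2/8$. So the sum of the first three terms is at least
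\[
\frac12+\frac{b^2|\bp|^2}8-\frac{b|\bp|}2=\frac18\big(b|\bp|-2\big)^2\geq0 .
\]
Since $|\varpi v_1v_3|\leq(bw)^{1/2}$, we obtain $\ddot\tau\leq\frac14bw\dot\tau^2+(bw)^{1/2}\dot\tau^2$. Finally,
\[
bN^2\dot\tau^2=\mu^2+\omega^2(\dot\xi)^2+\omega^3(\dot\xi)^2=\mu^2+e^{-2U}J_x^2+R^{-2}e^{2U}(J_y-AJ_x)^2,
\]
and $w/N^2=K^2R^{-4}e^{2U}$. Hence $bw\dot\tau^2=\Phi^2$.
\end{proof}

For $K=0$ the lemma says that $\ln R$ is concave along every causal geodesic. This recovers the completeness of Gowdy spacetimes \cite{R1} without any decay estimate.

\begin{proof}[Proof of the second part of Theorem~\ref{main} for smooth metrics]
Regard $\nu:=\dot\tau$ as a function of $\tau$, starting from $\tau_1:=\tau(\xi(0))$. Wherever $\nu\geq1$, Lemma~\ref{concave} gives $d\nu/d\tau\leq\Phi+\Phi^2/4$. Therefore
\begin{equation}\label{nu}
\nu(\tau)\leq\max\big(1,\nu(\tau_1)\big)+\int_{\tau_1}^\tau\sup_{\theta\in S^1}\Big(\Phi+\frac{\Phi^2}4\Big)\,d\tau' .
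\end{equation}
If $K=0$, then $\Phi=0$. If $K\neq0$, then $\Phi\leq Ce^{-\tau/2}$ by \eqref{Phi} and Lemma~\ref{orbits}. In both cases $\nu$ is bounded, and so $\tau(\xi(\lambda))\leq\tau_1+C\lambda$.

In a compact slab $[\tau_1,T]\times T^3$, causal curves parametrized by $\tau$ have bounded coordinate speed. A causal geodesic which remains in such a slab therefore has a future endpoint and can be extended. Thus $\tau\to\infty$ along every future inextendible causal geodesic, and this forces $\lambda\to\infty$.

The statement on maximal developments follows by choosing $R_0>R_*$ below the value of $R$ at $\xi(0)$.
\end{proof}

For a weakly regular metric the geodesic equation has no classical meaning. We interpret geodesics as limits, rather than through traces of the Christoffel symbols as in \cite{LS2}. This includes null geodesics, but no uniqueness is asserted. Since the orbits are compact, we consider only the projection of a curve to the $(\tau,\theta)$ cylinder.

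\begin{proposition}\label{weakgeo}
Let $g$ be weakly regular. Let $g_n$ be smooth solutions on $[R_0,\infty)\times T^3$ such that $K_n\to K$ and $(U_n,A_n,\eta_n,a_n)\to(U,A,\eta,a)$ locally uniformly. Let $\xi_n:[0,\infty)\to\Mcal$ be future directed causal geodesics of $g_n$. Suppose that their initial points and initial frame components $\omega_n^\alpha(\dot\xi_n(0))$ converge, with $\lim\omega^0_n(\dot\xi_n(0))>0$.

Then a subsequence of the projections $(\tau_n,\theta_n)$ converges locally uniformly on all of $[0,\infty)$. Every such limit is a locally Lipschitz causal curve for $-d\tau^2+m^2d\theta^2$. It satisfies $\tau(\lambda)\leq\tau(0)+C\lambda$, and $\tau(\lambda)\to\infty$ as $\lambda\to\infty$.
\end{proposition}

\begin{proof}
The constants $\mu^2,J_x,J_y$ of $\xi_n$ converge. Hence $\Phi_n$ converges locally uniformly to the function \eqref{Phi} formed with $g$ and the limiting constants. Lemma~\ref{orbits} applies to weakly regular solutions, so this limit is $O(e^{-\tau/2})$. By \eqref{nu}, there is a constant $C_1$ such that, for every $T$ and all $n\geq n(T)$, one has $\dot\tau_n\leq C_1$ as long as $\tau_n\leq T$.

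It follows that $\dot\tau_n\leq C_1$ on any given compact interval of $\lambda$, for all large $n$. Since $m_n|\dot\theta_n|\leq\dot\tau_n$, the Arzel\`a--Ascoli theorem gives all the assertions except the last one.

For the last assertion, work with $g_n$ and set
\[
\Theta:=|\bp|^2+|\bq|^2+2v_1\,\bp\cdot\bq=|\bq+v_1\bp|^2+b|\bp|^2=|\bp+v_1\bq|^2+b|\bq|^2 .
\]
The right-hand side of \eqref{hess} is at most $\frac34\Theta+C(1+w)$, with an absolute constant $C$. Along the geodesic, $d(\ln N)/d\tau=\frac14(\Theta+3-w)$. Hence
\[
\frac d{d\tau}\ln\big(N_n^3\dot\tau_n\big)\geq-C(1+w_n).
\]
So $\dot\tau_n$ has a positive lower bound, independent of $n$, as long as $\tau_n\leq T$. The limit curve therefore leaves every compact slab.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\end{document}
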